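# Bounded average rank for elliptic curves with prescribed torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any of Mazur's fifteen torsion groups other than $\mathbb Z/7$. We prove unconditionally that elliptic curves over $\mathbb Q$ with torsion containing $G$, ordered by height, have bounded average Mordell–Weil rank, and that the proportion with rank at least $r$ decays exponentially. For $\mathbb Z/7$ we prove the same under the Lindelöf hypothesis for Hecke $L$-functions. The main step is a second descent carried out on average over the family.

## 1. Introduction

Let $\mathcal E_G(X)$ be the set of elliptic curves over $\mathbb Q$ of naive height at most $X$ whose group of rational points contains $G$. Harron and Snowden [HS] showed that $\#\mathcal E_G(X)\asymp X^{1/d(G)}$ for an explicit $d(G)$. The following was known about ranks in these families.

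* Cho and Jeong [CJ] bounded the average *analytic* rank under GRH, with further moment hypotheses for the larger groups. To bound the Mordell–Weil rank this way one also needs the Birch–Swinnerton-Dyer conjecture.
* The average Mordell–Weil rank is bounded for trivial $G$ by Bhargava–Shankar [BS], and for $\mathbb Z/2$ and $\mathbb Z/3$ by Bhargava–Ho [BH].
* Koymans and Smith [KS], building on [KPS], control $\ell$-Selmer groups in families where the Galois module $E[\ell]$ is *constant*. As we check in §6, this suffices for $\mathbb Z/4$, $\mathbb Z/8$, $\mathbb Z/12$ and the four non-cyclic groups.

For $\mathbb Z/N$ with $N=5,6,7,9,10$, I know of no previous unconditional bound. A first descent by isogeny does not suffice, because the isogeny Selmer groups are unbounded on average [CV, Ph].

Write LH for the Lindelöf hypothesis, in the analytic conductor, for Hecke $L$-functions of number fields of degrees $7$ and $21$.

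**Theorem 1.** *Let $G\ne\mathbb Z/7$ be one of Mazur's groups. There are $c,C>0$ such that, for all $X$ and $r$,*
$$\#\{E\in\mathcal E_G(X):\operatorname{rank}E(\mathbb Q)\ge r\}\le Ce^{-cr}\,\#\mathcal E_G(X).$$
*In particular, the average rank and all moments of the rank are bounded. Under LH the same holds for $G=\mathbb Z/7$.*

The essentially new cases are $N=5,6,9,10$, which are unconditional, and $N=7$, which no longer needs Birch–Swinnerton-Dyer. I have not been able to remove LH for $N=7$.

**Method.** We show that few isogeny Selmer classes lift to the full $\ell$-Selmer group. As in [KPS], it suffices to treat classes supported on small primes. The obstruction to lifting is the Cassels–Tate pairing [Ca, Fi], which still depends on the large bad primes. We express its variation in the family through Hecke characters (§3), in the spirit of Rédei symbols. We then prove power-saving cancellation for these characters over the values of a binary form (§4). For $N=9$ this is a sum of $\mathrm{GL}_3$ coefficients over an irreducible cubic form. For $N=10$ it is a sum of $\mathrm{GL}_2$ coefficients over a quartic form.

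## 2. The families

For $N\in\{5,6,7,9,10\}$, the universal curve with a point of order $N$ is a semistable family over $\mathbb P^1$. The table gives its discriminant, up to a constant, in coordinates $t=(a,b)$ (see [CJ, §2]), and our choice of a prime $\ell$.

| $N$ | $\ell$ | discriminant |
|---|---|---|
| 5 | 5 | $a^5b^5(a^2-11ab-b^2)$ |
| 6 | 2 | $a^6b^2(a+b)^3(9a+b)$ |
| 7 | 7 | $a^7b^7(a-b)^7(a^3-8a^2b+5ab^2+b^3)$ |
| 9 | 3 | $a^9b^9(a-b)^9(a^2-ab+b^2)^3(a^3-6a^2b+3ab^2+b^3)$ |
| 10 | 2 | $a^{10}(a-b)^{10}(a^2-3ab+b^2)^2\,b^5(b-2a)^5(b^2+2ab-4a^2)$ |

In §§2–5, $E_t$ is either this family or, when $N\neq9$, its quotient by the marked subgroup of order $\ell$. In each of these nine families there is an exact sequence
$$0\to M_1\to E_t[\ell]\to M_2\to0,\qquad \{M_1,M_2\}=\{\mathbb Z/\ell,\mu_\ell\}.$$
Put
$$J(t)=\operatorname{im}\big(\operatorname{Sel}_\ell(E_t)\to H^1(\mathbb Q,M_2)\big).$$

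**Theorem 2.** *In each of the nine families, assuming LH if $N=7$, there is $c>0$ such that the number of $t\in\mathbb Z^2$ with $|t|\le H$, $E_t$ nonsingular and $\dim J(t)\ge r$ is $O(e^{-cr}H^2)$.*

### Cusps

At a place of multiplicative reduction, let $M^0\subset E[\ell]$ be the toric subgroup of order $\ell$. Call a cusp *negative* if $M^0=M_1$, and *positive* otherwise. A cusp of type $I_\nu$ with $\ell\nmid\nu$ is negative, because $M^0$ is then the only line fixed by inertia.

Dividing by $M_1$ changes $I_\nu$ to $I_{\nu/\ell}$ at positive cusps and to $I_{\ell\nu}$ at negative ones. It preserves the degree of the discriminant. So the negative cusps account for the fraction $1/(\ell+1)$ of that degree. It follows that the positive cusps are exactly those with $\ell\mid\nu$, except that the quadratic cusp for $N=9$ is negative. When $\ell=2$, positive cusps have $\nu\equiv2\pmod4$.

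Let $D(a,b)$ be the product of the irreducible factors of the discriminant whose multiplicity is prime to $\ell$. Let $K=\prod K_i$ be the étale algebra of its roots, of degree $n$, with maximal order $O$. The possibilities are:

* $N=5,6$: $n=2$, and $K=\mathbb Q^2$ or $\mathbb Q(\sqrt5)$.
* $N=9$: $K=\mathbb Q(\zeta_9)^+$.
* $N=10$: $K=\mathbb Q^2\times\mathbb Q(\sqrt5)$.
* $N=7$: $K=\mathbb Q(\zeta_7)^+$ or $\mathbb Q^3$.

Each $K_i$ is totally real of class number one. Fix a linear map $\alpha:\mathbb Z^2\to O$ whose $n$ conjugates are proportional to the $n$ linear factors of $D$. Put $\Pi=\alpha(\mathbb Q^2)\subset K$.

Fix a sufficiently large finite set $S\supset\{2,3,5,7\}$ of primes. Let $\Delta(t)$ be a constant multiple of the product of all the distinct irreducible factors of the discriminant. Choose the constant so that $N_{K/\mathbb Q}\alpha(t)\mid\Delta(t)$, and so that $p^2\mid\Delta(t)$ for every $p\in S$ and every $t$.

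### The extension class

Put $M_{21}=\operatorname{Hom}(M_2,M_1)$. The linear sections $M_2\to E_t[\ell]$ form an $M_{21}$-torsor $C(t)$. We write the group law on torsors additively. Given a homomorphism $h:\mu_\ell(K\otimes\bar{\mathbb Q})\to M_{21}$, let $C[\rho]$ be the pushout along $h$ of the torsor of $\ell$-th roots of $\rho$.

**Lemma 3.** *There are a Galois-equivariant $h$, nonzero on each of the $n$ factors $\mu_\ell$, and a constant torsor $C_0$ unramified outside $S$, such that*
$$C(t)\cong C_0+C[\alpha(t)]$$
*as finite étale torsors over $\{D\text{ invertible}\}\subset\mathbb A^2_{\mathbb Z[1/S]}$.*

*If $p\notin S$ and $t$ reduces to a positive cusp modulo $p$, then $M^0$ defines a point $s(t)\in C(t)(\mathbb Q_p)$ whose reduction depends only on $t\bmod p$.*

*Proof.* The $\ell$-torsion of the Néron model is finite étale over $U=\mathbb P^1\setminus\{D=0\}$, so $C$ extends over $U$. The torsor $\alpha^{1/\ell}$, taken modulo the diagonal $\mu_\ell$, descends to $U$. Over $\bar{\mathbb Q}$ it is the maximal abelian cover of $U$ of exponent $\ell$.

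Hence $C$ is geometrically its pushout along a unique $h$, which is equivariant by uniqueness. The monodromy at each zero of $D$ is nontrivial, so $h$ is nonzero on each factor. The torsor $C-C[\alpha]$ is geometrically trivial, hence constant.

Now spread out these objects over $\mathbb Z[1/S]$, together with the Néron model and its identity component. The reduction of $M^0$ is the $\ell$-torsion of the identity component at $t\bmod p$. ∎

**Lemma 4.** *Suppose $p\,\|\,\Delta(t)$. Let $\xi$ lie in the Kummer image of $E_t(\mathbb Q_p)$, with image $x\in H^1(\mathbb Q_p,M_2)$. If the cusp $t\bmod p$ is negative, then $x=0$. If it is positive, then the image of $\xi$ in $H^1(\mathbb Q_p,E_t[\ell]/M^0)=H^1(\mathbb Q_p,M_1)$ depends only on $x$ and $t\bmod p$.*

*Proof.* Let $\ell$ be odd. Over the unramified quadratic extension, Tate uniformization shows that $\xi$ comes from $H^1(M^0)$. Restriction to that extension is injective, so $\xi$ vanishes in $H^1(\mathbb Q_p,E_t[\ell]/M^0)$. Both claims follow.

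For $\ell=2$, write the family as $Y^2=X(X^2+A(t)X+B(t))$ with $M_1=\langle(0,0)\rangle$. By continuity it suffices to consider non-torsion points. Then $x$ is the square class of $X$.

At a negative cusp the component group has odd order, so we may assume the point has nonsingular reduction. Since $X^2+AX+B\equiv(X+A/2)^2$ as a polynomial modulo $p$, its value is a square. Hence so is $X$.

At a positive cusp, $v_p(B)$ is odd and $A$ is a unit. The quadratic has roots $e_1,e_2$ with $v_p(e_1)=v_p(B)$ and $e_2\equiv-A$. The image in question is the square class of $X-e_2$, which is also that of $X(X-e_1)$. We claim that it is $A^{v_p(X)}$.

If $v_p(X)<v_p(B)$, then $X(X-e_1)$ is a square. In that case either $v_p(X)\le0$ and $v_p(X)$ is even, or $A\equiv X-e_2$ is a square. If $v_p(X)\ge v_p(B)$, then $X-e_2\equiv A$. The numbers $v_p(X)$ and $v_p(X-e_1)$ then have the same parity and minimum $v_p(B)$, so both are odd. ∎

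## 3. Second descent and Hecke characters

Fix $z\ge\max S$. For $\Delta(t)\neq0$, let $m(t)$ be the largest divisor of $\Delta(t)$ composed of primes at most $z$. The *type* of $t$ is the pair $(m,\ t\bmod m^5)$, where $m=m(t)$.

Fix a type. Call $p\mid m$ *positive* if $p\,\|\,m$ and $t\bmod p$ is a positive cusp. Let $V\subset H^1(\mathbb Q,M_2)$ be the group of classes that are unramified outside $m$ and trivial at $\infty$ and at every non-positive $p\mid m$. Then $\#V\le\ell^{O(\omega(m))}$.

Consider the Selmer classes that are trivial at $\infty$, at all $p$ with $p^2\mid m$, and at all $p>z$ dividing $\Delta(t)$. Let $J^\flat(t)\subset J(t)$ be their image. Lemma 4 gives $J^\flat(t)\subset V$.

Let $\Omega$ be $\mathbb Q(\zeta_5),\mathbb Q,\mathbb Q(\zeta_7),\mathbb Q(\zeta_9),\mathbb Q(\sqrt5)$ for $N=5,6,7,9,10$ respectively. It contains $\mu_\ell$ and every $K_i$, and it is totally ramified at a prime of $S$. Elements of $V$ vanish at that prime, so inflation–restriction gives
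$$V\hookrightarrow H^1(\Omega,M_2).\tag{1}$$

Fix $0\ne x\in V$, represented by an $M_2$-torsor $\mathcal X=\operatorname{Spec}F$. By (1), each $L_i=K_i\otimes F$ is a field of degree $\ell$ over $K_i$. Put $L=\prod L_i$ and $\operatorname{Nm}=N_{L/K}$. Let $T=\prod T_i=\ker\operatorname{Nm}$, an anisotropic torus over $\mathbb Q$. The algebra $L$ is unramified outside $m$, and $F$ has a real place.

The Hasse norm theorem holds for $L/K$. Indeed, each $L_i/K_i$ becomes cyclic after a base change of degree prime to $\ell$, and $\ell$-th powers are norms.

Put
$$U_m=\prod_{p\mid m}(1+pO_{L,p})\prod_{p\nmid m}O_{L,p}^\times.$$
Call a unitary character $\Psi$ of $\mathbb A_L^\times/L^\times U_m$ *admissible* if $\Psi_\infty=\omega\circ\operatorname{Nm}$, where $\omega=\prod_{v\mid\infty}\operatorname{sgn}^{e_v}|\cdot|_v^{it_v}$ with $t_v=O_K(1)$.

For $\alpha\in O\cap K^\times$, let $\mathcal A(\alpha)$ be the set of ideals of $O_L$ whose norm is the prime-to-$m$ part of $\alpha O$. Set
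$$\lambda_\Psi(\alpha)=\sum_{\mathfrak a\in\mathcal A(\alpha)}\Psi(\mathfrak a).$$

**Proposition 5.** *Suppose $x\in J^\flat(t_0)$ for some $t_0$ of the given type. There are admissible characters $\Psi_y$ and constants $\kappa_y$ of modulus one, indexed by $y\in V$, with the following properties.*

1. *If $y\notin\langle x\rangle$, then $\Psi_y$ is nontrivial on every $T_i(\mathbb A)$.*
2. *The quantity*
$$\mathcal R_x(t)=\frac1{\#V}\sum_{y\in V}\kappa_y\,\omega_y(\alpha(t))\,\lambda_{\Psi_y}(\alpha(t))$$
*is nonnegative whenever $t\equiv t_0\pmod{m^5}$ and $D(t)\neq0$.*
3. *If $t$ has the given type and $x\in J^\flat(t)$, then $\mathcal R_x(t)\ge1$.*

*Proof.* **Lifts of torsors.** Let $\mathrm{Aff}$ be the Galois module of affine maps $\mathcal X\to M_1$. Taking linear parts gives
$$0\to M_1\to\mathrm{Aff}\to M_{21}\to0.$$
A *lift* of an $M_{21}$-torsor $C$ over a field $k$ is an $\mathrm{Aff}$-torsor $\Sigma$ with an identification $\Sigma/M_1=C$. The difference of two lifts of $C$ is a lift of the trivial torsor. Its fibre over the base point gives a class in $H^1(k,M_1)$.

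A point $r\in\mathcal X(k)$ gives a splitting $\iota_r:M_{21}\to\mathrm{Aff}$, whose image consists of the maps vanishing at $r$. It therefore gives a lift $\iota_rC$. We use two further constructions of lifts.

First, let $\xi\in H^1(k,E_t[\ell])$ map to $x$. Represent it by a torsor $\mathcal Y$ and fix an identification $\mathcal Y/M_1=\mathcal X$. The affine sections $\mathcal X\to\mathcal Y$ form a lift $\Sigma(\xi)$ of $C(t)$. If $\mathcal Y$ has a rational point above $r$, then $\Sigma(\xi)\cong\iota_rC(t)$.

Second, identify $\mu_\ell(L\otimes\bar k)$ with the maps $B:\mathcal X(\bar k)\to\mu_\ell(K\otimes\bar k)$. Define $\tilde h(B)\in\mathrm{Aff}$ by
$$\tilde h(B)(r')=\sum_r h(B(r))(r'-r).$$
Its linear part is $h(\operatorname{Nm}B)$. So for $\beta\in(L\otimes k)^\times$, pushing out $\beta^{1/\ell}$ along $\tilde h$ gives a lift $\Sigma[\beta]$ of $C[\operatorname{Nm}\beta]$. This construction takes products to sums. If $\beta$ equals $\alpha$ at a rational point $r$ and $1$ elsewhere, then $\Sigma[\beta]\cong\iota_rC[\alpha]$.

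On elements of norm one we obtain a homomorphism $\delta:T(k)\to H^1(k,M_1)$. It is the Kummer map followed by $\tilde h:T[\ell]\to M_1$. By Lemma 3, $\tilde h$ is nonzero on each $T_i[\ell]$.

**The characters.** For $y\in V$, define by the local Tate pairings
$$\psi_y(\tau)=\prod_v e\big(\operatorname{inv}_v(\delta(\tau_v)\cup y)\big),\qquad\tau\in T(\mathbb A),$$
where $e(s)=e^{2\pi is}$. This character is trivial on $T(\mathbb Q)$ by reciprocity, and on $T(\mathbb R)$ because $y_\infty=0$.

It is also trivial on $T(\mathbb A)\cap U_m$. At $p\nmid m$ both classes are unramified. At non-positive $p\mid m$ we have $y_p=0$. At positive $p$ the group $1+pO_{L,p}$ is pro-$p$, and $p\ne\ell$.

If $\gamma u\in T(\mathbb A)$ with $\gamma\in L^\times$ and $u\in U_m$, then the infinite places show that $\operatorname{Nm}\gamma=1$. So $\psi_y$ is a character of the compact image of $T(\mathbb A)$ in $\mathbb A_L^\times/L^\times U_m$. Extend it to a character $\Psi_y$ of the whole group. Its infinite component factors through the norm. The archimedean parameters of the unramified Hecke characters $\chi$ of $K$ form a cocompact subgroup of $\mathbb R^n$, so a twist by some $\chi\circ\operatorname{Nm}$ makes $\Psi_y$ admissible.

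Suppose $y\notin\langle x\rangle$. By (1) and Chebotarev's theorem, some $p\nmid m$ splits completely in $\Omega F$ and has $y_p\ne0$. At this prime $T_i$ is split, so $\delta:T_i(\mathbb Q_p)\to H^1(\mathbb Q_p,M_1)$ is onto. Local duality proves property 1.

**Positivity.** Let $t\equiv t_0\pmod{m^5}$ and put $\rho=\alpha(t)/\alpha(t_0)$. For $p\mid m$ we have $\rho\in1+p^4O_p$, so $\rho=w_p^{\ell^2}$ with $w_p\in1+pO_p$.

Take $\mathfrak a\in\mathcal A(\alpha(t))$ and $\mathfrak a_0\in\mathcal A(\alpha(t_0))$; we specify $\mathfrak a_0$ below. Units are norms of units in unramified extensions. Hence there is an idele $\beta$ of norm $\rho$ with $\beta_p=w_p^\ell$ for $p\mid m$ and with ideal $\mathfrak a\mathfrak a_0^{-1}$. By Hasse's theorem, $\rho=\operatorname{Nm}\gamma$ for some $\gamma\in L^\times$. Then
$$\frac{\omega_y(\alpha(t))\Psi_y(\mathfrak a)}{\omega_y(\alpha(t_0))\Psi_y(\mathfrak a_0)}=\Psi_y(\beta)=\psi_y(\beta/\gamma).\tag{2}$$
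The right side is a character in $y$, so its average over $V$ is $0$ or $1$. Taking $\kappa_y^{-1}$ to be the denominator in (2) proves property 2.

**Detection.** Let $\xi$ be a Selmer class witnessing $x\in J^\flat(t)$. For each $p\nmid m$ we choose $b_p\in O_{L,p}$ of norm $\alpha(t)$ such that $\Sigma(\xi)-\Sigma[b_p]$ is an unramified lift of $C_0$.

If $p\nmid\Delta(t)$, any unit of that norm will do. If $p\mid\Delta(t)$, then $\xi_p=0$, so $\mathcal Y$ has a $\mathbb Q_p$-point above some $r$. Take $b_p$ equal to $\alpha(t)$ at $r$ and $1$ elsewhere. The difference is then $\iota_rC_0$.

The $b_p$ define an ideal $\mathfrak a\in\mathcal A(\alpha(t))$. Define $b_{0,p}$ and $\mathfrak a_0$ in the same way from a fixed witness $\xi_0$ for $t_0$. We show that (2) equals $1$ for every $y$. We may take $\beta_p=b_p/b_{0,p}$ for $p\nmid m$.

Both $\Sigma=\Sigma(\xi)-\Sigma(\xi_0)$ and $\Sigma[\gamma]$ are global lifts of $C[\rho]$, and
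$$\delta(\beta_v/\gamma)=(\Sigma-\Sigma[\gamma])_v+(\Sigma[\beta_v]-\Sigma).$$
The first term is a global class, so it contributes nothing by reciprocity. The second pairs trivially with $y$ at every place:

* At $\infty$ and at non-positive $p\mid m$, we have $y_v=0$.
* At $p\nmid m$, it is a difference of two unramified lifts of $C_0$, and $y$ is unramified.
* Let $p$ be positive. By Lemma 3, the point $s(t)-s(t_0)$ of $C[\rho]$ reduces to the base point of $C[1]$. So does the point given by the root $w_p^\ell$ of $\rho$. The two points therefore coincide. The fibre of $\Sigma[\beta_p]$ above this point has the rational point given by $w_p$. The fibre of $\Sigma(\xi)$ above $s(t)$ is $\mathcal Y/M^0$. By Lemma 4 its class is the same for $t$ and $t_0$, so the fibre of $\Sigma$ is also trivial. Thus $\Sigma[\beta_p]\cong\Sigma$.

This proves property 3. ∎

## 4. Cancellation along the plane $\Pi$

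Fix a small $\varepsilon>0$. Write $A\preccurlyeq B$ for $A\ll_\varepsilon H^{C\varepsilon}B$, where $C$ depends only on the family. Call a smooth function *tame* if it is supported in a ball of radius $\preccurlyeq1$ about the origin and its derivatives of order $j$ are $O_j(H^{C(j+1)\varepsilon})$.

Keep the notation of §3, with $m\le H^\varepsilon$. Take the following data:

* an admissible $\Psi$ that is nontrivial on every $T_i(\mathbb A)$;
* an integer $q\preccurlyeq1$ and $\alpha_0\in O$ with $q\in\alpha_0p^4O_p$ for all $p\mid m$;
* a product $W=\prod W_i$ of tame functions on the spaces $K_i\otimes\mathbb R$, vanishing when some real coordinate has absolute value below $H^{-\varepsilon}/2$.

For $\alpha\in O$ put
$$f(\alpha)=\lambda_\Psi(\alpha)\,W(\alpha/H)\,1_{\alpha\equiv\alpha_0\ (q)}=\prod_if_i(\alpha_i).$$

**Theorem 6.** *Assuming LH if $\ell=7$, we have $\sum_{\alpha\in\Pi\cap O}f(\alpha)\preccurlyeq H^{2-1/200}$.*

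Put $R=n-2$ and fix a linear surjection $\vartheta:O\to\mathbb Z^R$ with kernel $\Pi\cap O$. For $j\in\mathbb Z^R$ and squarefree $Q$, put
$$A(j)=\sum_{\vartheta\alpha=j}f(\alpha),\qquad c_Q(j)=\prod_{p\mid Q}(p^R1_{p\mid j}-1).$$
We must bound $A(0)$.

Any two of the $n$ geometric coordinates are independent on $\Pi$. For $n=4$ the same therefore holds on its orthogonal complement $\Pi^\perp$ under the trace form. For $n=3$, no coordinate vanishes on $\Pi^\perp$.

### 4.1. Poisson summation

Let $\varpi$ be the idele of $K$ equal to $\alpha_0$ at $p\mid m$ and $1$ elsewhere. We may assume $f\neq0$. By Hasse's theorem, the ideles $b$ of $L$ with $\varpi\operatorname{Nm}b\in K^\times$ then form a single coset $b_0L^\times T(\mathbb A)$. Their idelic norms satisfy $1\le|b_i|\preccurlyeq1$ in each factor $L_i$.

Fix a Haar measure on $T(\mathbb R)$, and give $T(\mathbb A_f)\cap U_m$ volume $1$. Then
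$$\operatorname{vol}(T(\mathbb Q)\backslash T(\mathbb A))\preccurlyeq1.$$
Indeed, Minkowski's theorem gives, for each $\tau$, an element $\gamma\in L^\times$ with $\tau\gamma$ integral and of archimedean size $\preccurlyeq1$. There are $\preccurlyeq1$ possible values of $\operatorname{Nm}\gamma$, and the set of such ideles with a given norm has volume $\preccurlyeq1$.

Fix a smooth function $w_0$ on $L_{\mathbb R}^\times$, invariant under the totally positive elements of $K_{\mathbb R}$ and compactly supported modulo them, with $\int_{T(\mathbb R)}w_0(\tau\beta)\,d\tau=1$ for all $\beta$. Define $\Phi=\prod\Phi_v$ as follows:

* $\Phi_\infty(\beta)=w_0(\beta)\,\omega(\operatorname{Nm}\beta)^{-1}W(\operatorname{Nm}\beta/H)$.
* $\Phi_p$ is the indicator of the $\beta\in O_{L,p}$ with $\varpi_p\operatorname{Nm}\beta\equiv\alpha_0\pmod q$, with the extra condition $\beta\equiv1\pmod p$ if $p\mid m$.

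With $P=H^{1/\ell}$, the function $\phi(\beta)=\Phi_\infty(P\beta)$ is tame. For $(Q,q)=1$, let $\Phi^Q(\beta)=\Phi(\beta)\prod_{p\mid Q}c_p(\vartheta\operatorname{Nm}\beta_p)$. Then
$$\sum_\alpha f(\alpha)c_Q(\vartheta\alpha)=\int_{T(\mathbb Q)\backslash T(\mathbb A)}\Psi(b)\sum_{\gamma\in L}\Phi^Q(b\gamma)\,d\tau,\qquad b=b_0\tau.$$
To see this, unfold the right side and sort the terms by $\alpha=\varpi\operatorname{Nm}(b\gamma)$. Each ideal in $\mathcal A(\alpha)$ contributes one coset of $T(\mathbb A_f)\cap U_m$.

Apply adelic Poisson summation in $\gamma$. The dual terms with $i$-th component zero are invariant under $T_i(\mathbb A)$, so they integrate to zero against $\Psi$.

Put $q_*=q\,|\operatorname{disc}L|$ and
$$\Lambda=\{\beta\in b^{-1}L:\ q_*\beta\text{ is integral at all finite places}\}.$$
This is a lattice in $L_{\mathbb R}$ of covolume $\preccurlyeq1$. Norms of integral ideals are at least $1$, so its nonzero vectors have length $\gg H^{-O(\varepsilon)}$. All its successive minima are therefore $H^{O(\varepsilon)}$. Let $\Lambda^\times$ be the set of its elements with no zero component, and define
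$$\sigma_p(\beta)=p^{-5}\sum_{\gamma\in O_L/p}c_p(\vartheta\operatorname{Nm}\gamma)\,e\big(\operatorname{Tr}_{L/\mathbb Q}(\beta_p\gamma)/p\big).$$
This function is invariant under multiplying $\beta_p$ by $\mathbb F_p^\times$ or by $T(\mathbb F_p)$. Rescaling the dual variable by $Q$ gives
$$\sum_\alpha f(\alpha)c_Q(\vartheta\alpha)=Q^5\Big(\frac PQ\Big)^{n\ell}\int\frac{\Psi(b)}{|b|}\sum_{\beta\in\Lambda^\times}G_Q(\beta)\prod_{p\mid Q}\sigma_p(\beta)\,d\tau.\tag{3}$$
Here $G_Q(\beta)=u_Q(\beta)\hat\phi(P\beta_\infty/Q)$, where $|u_Q|\le1$ and $u_Q$ is periodic modulo $q_*\Lambda$.

If $n=2$, take $Q=1$. The rapid decay of $\hat\phi$ makes (3) smaller than any power of $H$. This proves Theorem 6 for $n=2$.

### 4.2. A mean-square bound

**Lemma 7.** *Let $K$ be $\mathbb Q$ or one of our cubic fields, of degree $n$. Let $f$ be as above and let $\vartheta:O\to\mathbb Z$ be a fixed linear form. Assume $\ell=3$, or $\ell=7$ and LH. For $k\le H^{1/2}$ and $|\zeta|\le1/(kH^{1/2})$,*
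$$\sum_{a\in(O/k)^\times}\Big|\sum_\alpha f(\alpha)\,e\Big(\frac{\vartheta(a\alpha)}k+\zeta\vartheta(\alpha)\Big)\Big|^2\preccurlyeq H^{3n/2}.$$

*Proof.* Write $\alpha=d\nu$, where $d$ is composed of primes dividing $qk$ and $(\nu,qk)=1$. Up to units there are $H^{o(1)}$ choices of $d$, so we may fix $d$. Expand the congruence modulo $q$ into $\preccurlyeq1$ multiplicative characters of $\nu$, and fix one of them, $\chi_0$. Insert a smooth dyadic cutoff $w(|N\nu|/Y)$, where $Y\preccurlyeq H^n$.

The additive character $\nu\mapsto e(\vartheta(d\nu)/k)$ has some conductor $\mathfrak k\mid k$. Its multiplicative Fourier coefficients on $(O/\mathfrak k)^\times$ are normalized Gauss sums, of size $\preccurlyeq N\mathfrak k^{-1/2}$. Orthogonality in $a$ therefore bounds our expression by
$$\preccurlyeq\frac{k^n}{N\mathfrak k}\sum_{\chi_1\bmod\mathfrak k}\Big|\sum_{(\nu,qk)=1}\lambda_\Psi(\nu)\,\chi_0\chi_1(\nu)\,w(|N\nu|/Y)\,g(\nu)\Big|^2,$$
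where $g(\nu)=W(d\nu/H)e(\zeta\vartheta(d\nu))$.

Group the $\nu$ by the ideal they generate, and apply Poisson summation to $O^\times\subset K_{\mathbb R}^\times$. The inner sum becomes $\int\hat g(\chi_\infty)\mathcal S(\chi)\,d\chi$. The integral is over Hecke characters with finite part $\chi_0\chi_1$, the measure is Haar measure, and
$$\mathcal S(\chi)=\sum_{(\mathfrak n,qk)=1}\lambda_\Psi(\mathfrak n)\chi(\mathfrak n)w(N\mathfrak n/Y).$$
By Plancherel, $\int|\hat g|^2d\chi\preccurlyeq1$. By integration by parts, $\hat g$ is negligible unless all archimedean parameters are at most $Z=H^{1/2+O(\varepsilon)}/k$.

Let $\mathcal F$ be the set of Hecke characters modulo $q\mathfrak k$ with parameters at most $Z$. Its measure is $\preccurlyeq\mathcal C$, where
$$\mathcal C=N\mathfrak k\,(H^{1/2}/k)^n\le H^{n/2}.$$
By Cauchy's inequality our expression is $\preccurlyeq H^{n/2}\mathcal C^{-1}\int_{\mathcal F}|\mathcal S(\chi)|^2d\chi$. It now suffices to prove
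$$\int_{\mathcal F}|\mathcal S(\chi)|^2d\chi\preccurlyeq Y\mathcal C+\mathcal C^3.\tag{4}$$

The character $\Psi_\chi=\Psi\cdot(\chi\circ\operatorname{Nm})$ is nontrivial on $T(\mathbb A)$, so its $L$-function is entire. Under LH, $\mathcal S(\chi)\preccurlyeq Y^{1/2}$, and (4) follows.

For $\ell=3$ we use the large sieve inequality
$$\int_{\mathcal F}\Big|\sum_{N\mathfrak n\le M,\ (\mathfrak n,qk)=1}a_{\mathfrak n}\chi(\mathfrak n)\Big|^2d\chi\preccurlyeq(\mathcal C+M)\sum|a_{\mathfrak n}|^2.\tag{5}$$
To prove it, majorize the archimedean cutoff by a function with compactly supported Fourier transform, and expand the square. Two ideals interact only if they have generators that are congruent modulo $\mathfrak k$ and have ratio $1+O(1/Z)$ at every real place. Each ideal has $O(1+M/(Z^nN\mathfrak k))$ such partners, which gives (5).

By Möbius inversion over $L$, the sum $\mathcal S(\chi)$ is a combination of $\preccurlyeq1$ sums $\sum_{\mathfrak a}\Psi_\chi(\mathfrak a)w(N\mathfrak a/Y')$ with $Y'\le Y$ and $\Psi_\chi$ primitive. The analytic conductor of $\Psi_\chi$ is $\preccurlyeq\mathcal C^3$.

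Apply Mellin inversion and Hecke's functional equation. Dual terms of norm exceeding $H^{O(\varepsilon)}\mathcal C^3/Y'$ are negligible. For the others, move the contour to the critical line, where the root number, conductor and gamma factors together have modulus one. Up to a negligible error, the sum is
$$\ll Y'^{1/2}\int_{\mathbb R}\Big|\sum_{N\mathfrak a\le H^{O(\varepsilon)}\mathcal C^3/Y'}\overline{\Psi_\chi}(\mathfrak a)\,N\mathfrak a^{-1/2+iv}\Big|\frac{dv}{1+v^2}.$$
Factor out the part of $\mathfrak a$ above $qk$, for which there are $\preccurlyeq1$ choices. Then (5) bounds the mean square by $\preccurlyeq Y'(\mathcal C+\mathcal C^3/Y')$. This proves (4). ∎

**The case $K=\mathbb Q^3$, $\ell=7$.** Write $\hat f_i(\theta)=\sum f_i(\alpha)e(\operatorname{Tr}\theta\alpha)$. Lemma 7 and Dirichlet's approximation theorem give $\sup|\hat f_1|\preccurlyeq H^{3/4}$. For fixed nonzero integers $d_i$, Cauchy's inequality and Parseval give
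$$A(0)=\int_0^1\prod_i\hat f_i(d_i\theta)\,d\theta\preccurlyeq H^{3/4}\cdot H.$$
This settles the case.

In all remaining cases we claim that
$$\sum_j|A(j)|^2\preccurlyeq H^4.\tag{6}$$

If $K$ is a cubic field, use Parseval and cover the circle by the arcs $|\theta-a/k|\le1/(kH^{1/2})$. Since $(\mathbb Z/k)^\times\subset(O/k)^\times$, Lemma 7 bounds the left side by
$$\preccurlyeq\sum_{k\le H^{1/2}}\frac{H^{9/2}}{kH^{1/2}}\preccurlyeq H^4.$$

Now let $K=\mathbb Q^2\times\mathbb Q(\sqrt5)$. For $i=1,2$, the character $\Psi_i$ of the real quadratic field $F$ does not factor through the norm. Up to a twist by $|\cdot|^{it}$, it corresponds to a Maass newform $g$ of eigenvalue $1/4$ and level $N_g\preccurlyeq1$. Wilton's bound with level dependence [HM, §2] states that, uniformly in $\theta$,
$$\sum_{k\le Y}\lambda_g(k)e(k\theta)\ll N_g^{O(1)}Y^{1/2+\varepsilon}.$$
Detecting the congruence by additive characters and summing by parts gives $\sup|\hat f_i|\preccurlyeq H^{1/2}$ for $i=1,2$.

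The left side of (6) is the mean of $|\hat f_1\hat f_2\hat f_3|^2$ over the real torus attached to $\Pi^\perp$. This torus surjects onto the torus on which $\hat f_3$ is defined. So the mean of $|\hat f_3|^2$ is $\sum|f_3|^2\preccurlyeq H^2$, and (6) follows.

### 4.3. Choosing the moduli

We use a form of Jutila's circle method [Ju]. Let $\mathcal Q\subset[Q_0,4Q_0]$ be a set of $\gg Q_0/\log^2H$ squarefree integers coprime to $q$, where $Q_0\le H$. Let $I(j)$ be the average of $c_Q(j)/c_Q(0)$ over $Q\in\mathcal Q$. Then $I(0)=1$.

For $j\ne0$, the bound $|c_Q(j)|\le\gcd(Q,j)^R$ gives
$$I(j)\preccurlyeq Q_0^{-R}\sum_{d\mid j,\ d\le4Q_0}d^{R-1}.$$
By the divisor bound,
$$\sum_{0<|j|\preccurlyeq H}|I(j)|^2\preccurlyeq Q_0^{-2R}\sum_{d\le4Q_0}d^{2R-2}(H/d)^R\preccurlyeq H^RQ_0^{-R-1}.$$
Together with (6), this yields
$$A(0)-\sum_\alpha f(\alpha)I(\vartheta\alpha)\preccurlyeq H^2\big(H^RQ_0^{-R-1}\big)^{1/2}.\tag{7}$$

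**The case $K=\mathbb Q(\zeta_7)^+$.** Let $Q_0=H^{2/3}$, and let $\mathcal Q$ consist of primes $p$ inert in $K$. The terms with $p\mid\alpha$ contribute $\preccurlyeq H$.

On $(O/p)^\times$, the function $c_p(\vartheta\alpha)/c_p(0)$ is $\mathbb F_p^\times$-invariant and has mean square $O(1/p)$. It is therefore a combination of $O(p^2)$ multiplicative characters whose coefficients have total absolute value $O(p^{1/2})$. For each character $\chi$, the expansion in the proof of Lemma 7 and LH give $\sum f(\alpha)\chi(\alpha)\preccurlyeq H^{3/2}$. Hence (7) gives $A(0)\preccurlyeq H^{11/6}$.

### 4.4. The cases $N=9$ and $N=10$

Here $(n,\ell,R)=(3,3,1)$ or $(4,2,2)$. In both cases $n\ell+R=10$. Put
$$Q_0=H^{R/(R+1)+1/200},\qquad B=Q_0/P=H^{1/6+1/200}.$$
As in [Mu], we use factorable moduli $Q=p_1p_2$. Take all primes
$$p_1\in[H^{1/20},2H^{1/20}],\qquad p_2\in[Q_0H^{-1/20},2Q_0H^{-1/20}]$$
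that are inert in the factor of $K$ other than $\mathbb Q$. The error in (7) is then $\preccurlyeq H^{2-1/200}$.

We prove two estimates, uniformly in $b$, in $p_2$, and in coefficients $v_Q\ll1$:
$$\sum_{\beta\in\Lambda^\times,\ |\beta_\infty|\preccurlyeq B}|\sigma_{p_2}(\beta)|^2\preccurlyeq B^{n\ell},\tag{8}$$
$$\sum_{\beta\in\Lambda}\Big|\operatorname*{avg}_{p_1}v_QG_Q(\beta)\sigma_{p_1}(\beta)\Big|^2\preccurlyeq B^{n\ell}H^{-1/20}.\tag{9}$$
Terms of (3) outside the range in (8) are negligible. Thus (3), (8), (9) and Cauchy's inequality give
$$\sum_\alpha f(\alpha)I(\vartheta\alpha)\preccurlyeq Q_0^{5-R}H^{-1/40}\le H^{2+4/200-1/40}=H^{2-1/200},$$
as required.

*Proof of (9).* Each fibre of $\operatorname{Nm}:O_L/p\to O/p$ has $O(p^{n(\ell-1)})$ points. So $\vartheta\operatorname{Nm}\gamma=0$ has $O(p^{n\ell-R})$ solutions modulo $p$. Fourier inversion and Parseval give
$$\operatorname*{avg}_{\beta\bmod p}\sigma_p(\beta)=p^{-5}c_p(0)\ll p^{-3},\qquad \operatorname*{avg}_{\beta\bmod p}|\sigma_p(\beta)|^2\ll p^{n\ell+R-10}=1.\tag{10}$$

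Expand the square in (9), with primes $p_1,p_1'$, and split $\Lambda$ into cosets of $q_*p_1p_1'\Lambda$. The archimedean weight has Fourier transform supported in a ball of radius $\preccurlyeq1/B$, and $p_1p_1'\ll H^{1/10}$. By Poisson summation this weight has the same sum on every coset.

By the Chinese remainder theorem and (10), the pair $p_1,p_1'$ contributes $\preccurlyeq B^{n\ell}$ if $p_1=p_1'$, and $\preccurlyeq B^{n\ell}(p_1p_1')^{-3}$ otherwise. Averaging proves (9).

*Proof of (8).* Write $p=p_2$. To each $\beta$ attach $\mu=\varpi^{-1}\operatorname{Nm}\beta\in K^\times$. These elements have size $\preccurlyeq B^\ell$ and a common denominator $\preccurlyeq1$ prime to $p$. Also $\mu=\operatorname{Nm}\beta_p$ at $p$.

Suppose $\ell=3$. Here $B^3=H^{0.515}$ and $p\asymp H^{0.455}$, so $v_p(\mu)\le1$. Thus $\beta\bmod p$ vanishes in at most one factor of $O_L/p$, and that factor has degree one over $O/p$. Its stabilizer in $T(\mathbb F_p)$ is therefore trivial, and its orbit has $\gg p^6$ elements. By (10), the sum of $|\sigma_p|^2$ over representatives of the orbits that occur is $O(p^3)$.

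An orbit determines $\mu\bmod p$, which leaves $\preccurlyeq(B^3/p)^3$ choices of $\mu$. Each $\mu$ comes from $H^{o(1)}$ points $\beta$. Indeed, the divisor bound controls the ideal of $\beta$, and a field of bounded degree has $(\log H)^{O(1)}$ units of logarithmic height $O(\log H)$. The total is $\preccurlyeq B^9$.

Suppose $\ell=2$. Here $B^2<H^{0.35}$ and $p>H^{0.6}$, so $\mu$ and $\beta$ are units modulo $p$. Write
$$c_p(\vartheta\alpha)=\sum_{0\ne a\in\Pi^\perp\bmod p}e(\operatorname{Tr}(a\alpha)/p).$$
If $a$ is not a unit, the resulting sum over $\gamma$ vanishes. Otherwise, completing the square evaluates it as $\pm p^4e(-\operatorname{Tr}(\mu/a)/p)$, with sign independent of $a$.

The function $\operatorname{Tr}(\mu/a)=\sum_{i=1}^4\mu_i/a_i$ has four distinct polar lines in $\Pi^\perp$. Its numerator is therefore a nonzero binary cubic form, which vanishes on at most three lines. Each of those lines contributes $O(p^5)$, and each of the other $O(p)$ lines contributes $O(p^4)$. Thus $\sigma_p(\beta)\ll1$, which gives (8).

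This completes the proof of Theorem 6. ∎

## 5. Proof of Theorem 2

Put $z=H^{1/u}$, where $u_0\le u\le c_0\log H$. The constant $u_0$ is large and $c_0$ is small, both in terms of $\varepsilon$.

Let $\varrho(d)$ be the density of $t\in\mathbb Z^2$ with $d\mid\Delta(t)$. This function is multiplicative. Since $\Delta$ is a binary form without repeated factors,
$$\varrho(p)\ll p^{-1},\qquad\varrho(p^k)\ll\min(p^{-2},p^{-k/\deg\Delta})\quad(k\ge2).$$
We may assume $\varrho(p)\le1/2$ for $p\notin S$.

### Exceptional parameters

Call $t$ *good* if $|t|\le H$, $\Delta(t)\ne0$, and:

* $m(t)\le H^\varepsilon$;
* at most $u$ primes satisfy $p^2\mid m(t)$;
* every real coordinate of $\alpha(t)$ has absolute value at least $H^{1-\varepsilon}$.

We claim that all but $O(e^{-cu}H^2)$ parameters are good.

If $m(t)>H^\varepsilon$, then $m(t)$ has a divisor $m'\in(H^\varepsilon,H^{2\varepsilon}]$. Put $\sigma=1/\log z$, and write $k^\sigma=\sum_{d\mid k}\varphi_\sigma(d)$ with $\varphi_\sigma\ge0$ multiplicative. Then
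$$e^{\varepsilon u}\le m'^{\,\sigma}\le\sum_{d\mid m(t),\ d\le H}\varphi_\sigma(d).$$
The mean of the right side is
$$\ll\prod_{p\le z}\Big(1+O\Big(\frac{\sigma\log p}p+p^{-3/2}\Big)\Big)\ll1.$$
Markov's inequality handles the first condition. If the first holds and the second fails, then at least $2^u$ squarefree $d\le H^\varepsilon$ satisfy $d^2\mid\Delta(t)$. The mean number of such $d$ is $O(1)$. The third condition fails for $O(H^{2-\varepsilon})$ parameters. This proves the claim.

The integer $\Delta(t)$ has $O(u)$ prime factors above $z$, and each local Kummer image has dimension at most $3$. So for good $t$,
$$\dim J(t)\le\dim J^\flat(t)+O(u).\tag{11}$$
We shall prove
$$\sum_{t\text{ good}}\#J^\flat(t)\ll u^{O(1)}H^2.\tag{12}$$

### The sieve

Fix a type $(m,t_0\bmod m^5)$ with $m\le H^\varepsilon$. There are $\preccurlyeq1$ types. Let $\lambda_d^+$ be the upper-bound weights of the fundamental lemma [IK, Lemma 6.3], of level $H^\varepsilon$ and a large fixed dimension. Put
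$$\theta(t)=\sum_{d\mid\Delta(t)}\lambda_d^+,$$
where $d$ runs over squarefree products of primes $p\le z$ not dividing $m$. Then $\theta\ge0$ everywhere, and $\theta(t)=1$ if $t$ has the given type.

Choose $W$ as in §4, with $0\le W\le1$ and bounded support, such that $W(\alpha(t)/H)=1$ for all good $t$. For each nonzero $x\in V$ that occurs, Proposition 5 gives
$$\#\{t\text{ good of this type}:x\in J^\flat(t)\}\le\sum_{t\equiv t_0\ (m^5)}W(\alpha(t)/H)\,\theta(t)\,\mathcal R_x(t).\tag{13}$$

Consider a term of $\mathcal R_x$ with $y\notin\langle x\rangle$. Open $\theta$, split $\alpha(t)$ into $\preccurlyeq1$ residue classes, and absorb $\omega_y$ into $W$. Theorem 6 bounds the contribution by $\preccurlyeq H^{2-1/200}$.

The $\ell$ terms with $y\in\langle x\rangle$ contribute at most $\ell\,\mathcal D/\#V$, where
$$\mathcal D=\sum_{t\equiv t_0\ (m^5)}W(\alpha(t)/H)\,\theta(t)\,\#\mathcal A(\alpha(t)).$$
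Let $k$ be the prime-to-$m$ part of $|N_{K/\mathbb Q}\alpha(t)|$. Then $\#\mathcal A(\alpha(t))\le\tau(k)^{O(1)}$, where $\tau$ is the divisor function. Landreau's inequality [La] gives a constant $C_1$ with
$$\#\mathcal A(\alpha(t))\ll\sum_{d'\mid\Delta(t),\ (d',m)=1,\ d'\le H^{1/10}}\tau(d')^{C_1}.$$

Insert this, majorize $W$ by a box, and count points in residue classes. The total error is $O(H^{3/2})$. By positivity, we may then extend the main term to all $d'$ composed of primes $p\le H$ not dividing $m$. This gives
$$\mathcal D\ll\frac{H^2}{m^{10}}\,\mathbb E\Big[\theta\prod_{p\le H,\ p\nmid m}g_p\Big]+H^{3/2},\qquad g_p(t)=\sum_{k\ge0,\ p^k\mid\Delta(t)}(k+1)^{C_1},$$
where $\mathbb E$ is the Haar mean on $\widehat{\mathbb Z}^2$.

We have $\mathbb Eg_p=1+O(1/p)$. Weight the measure at each $p$ by $g_p/\mathbb Eg_p$. The events $p\nmid\Delta(t)$ remain independent and now have probability $(1-\varrho(p))/\mathbb Eg_p$. This is a sieve problem of bounded dimension, so the fundamental lemma gives
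$$\mathcal D\ll u^{O(1)}\frac{H^2}{m^{10}}\prod_{p\le z,\ p\nmid m}(1-\varrho(p))+H^{3/2}.$$

Sum (13) over $x\in V$, which cancels the factor $1/\#V$. Then sum over types. The number $m^{-10}\prod_{p\le z,\,p\nmid m}(1-\varrho(p))$ is the Haar measure of the set of parameters of the given type. These sets are disjoint, so the numbers sum to at most $1$. The error terms total $\preccurlyeq H^{2-1/200}$. Fixing $\varepsilon$ small enough proves (12).

By (11), (12) and Markov's inequality, the proportion of $t$ with $\dim J(t)\ge r$ is
$$\ll e^{-cu}+\ell^{\,O(u)-r}.$$
Since $\dim J(t)\ll\log H$ always, we may assume that $r$ is large and $r\ll\log H$. Take $u$ to be a sufficiently small constant multiple of $r$. ∎

## 6. Proof of Theorem 1

For each $G$, every curve in $\mathcal E_G(X)$ arises from an integer parameter in a weighted box with $O(X^{1/d(G)})$ points [HS]. So it suffices to prove exponential tail bounds over such boxes.

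For $G$ trivial, $\mathbb Z/2$ or $\mathbb Z/3$, the average size of the $2$-, $3$- or $2$-Selmer group respectively is bounded [BS, BH]. Markov's inequality gives the result.

### The groups $\mathbb Z/N$ with $N=5,6,7,10$

Let $\varphi:E\to E'$ be our $\ell$-isogeny, and let $J,J'$ be the groups attached to the two families. The Kummer maps embed $E(\mathbb Q)/\hat\varphi E'(\mathbb Q)$ in $J(t)$, and $E'(\mathbb Q)/\varphi E(\mathbb Q)$ in $J'(t)$. Hence
$$\operatorname{rank}E_t(\mathbb Q)\le\dim J(t)+\dim J'(t),$$
and Theorem 2 applies to both terms.

### Constant torsion modules

Write $\operatorname{Tam}$ for the product of the Tamagawa numbers. We use the following case of [KS, Theorem 2.7 and §6].

> Let $A$ be an elliptic curve over $\mathbb Q(a,b)$ whose $\ell$-torsion is defined over $k(a,b)$ for a number field $k$. For a nonsingular fibre $A_t$, let $\mathcal T(t)$ be the maximum of $1$ and the ratios $\operatorname{Tam}(A')/\operatorname{Tam}(A_t)$ over rational $\ell$-isogenies $A_t\to A'$. Then $\#\operatorname{Sel}_\ell(A_t)/\mathcal T(t)$ has bounded mean over weighted boxes of integer parameters.

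We also need small moments of Tamagawa ratios. Such a ratio is a product of bounded local factors. Suppose the factor at $p$ equals $\ell^k$, for $k\ne0$, with probabilities whose sum over $p\le H$ is $w_k\log\log H+O(1)$. The upper-bound sieve for multiplicative weights, for example [KS, Theorem 3.2], bounds its $\kappa$-th moment by
$$\ll(\log H)^{\sum_kw_k(\ell^{k\kappa}-1)}.$$
If the *drift* $\sum_kkw_k$ is negative, this is $O(1)$ for small $\kappa>0$. The logarithm of the ratio then has an exponential upper tail.

Each irreducible factor of the discriminant has total weight $1$. Its primes of split reduction have weight $1$ or $1/2$, according as the node is split over the function field of that factor or not.

### The group $\mathbb Z/9$

Let $P$ be the marked point, and put $E_1=E/\langle3P\rangle$ and $E_2=E/\langle P\rangle$. Then $E_1[3]\cong\mathbb Z/3\oplus\mu_3$ is constant, and the two $3$-isogenies from $E_1$ lead to $E$ and $E_2$.

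By the degree count in §2, the indices $\nu$ of the fibres $I_\nu$ of $(E,E_1,E_2)$ are:

* $(9,3,1)$ at the three rational cusps;
* $(3,9,3)$ at the quadratic cusp;
* $(1,3,9)$ at the cubic cusp.

The rational cusps are split, since $P$ generates the component group there. Thus $\operatorname{Tam}(E_1)/\operatorname{Tam}(E)$ has drift at most $-3+2$, and $\operatorname{Tam}(E_2)/\operatorname{Tam}(E)$ has drift at most $-6+2$.

For $\varphi:E\to E_1$, Cassels' formula [Ca] gives
$$\#\operatorname{Sel}_\varphi(E)\asymp\#\operatorname{Sel}_{\hat\varphi}(E_1)\frac{\operatorname{Tam}E_1}{\operatorname{Tam}E}\ll\frac{\#\operatorname{Sel}_3(E_1)}{\mathcal T(t)}\max\Big(1,\frac{\operatorname{Tam}E_1}{\operatorname{Tam}E},\frac{\operatorname{Tam}E_2}{\operatorname{Tam}E}\Big).$$
So $\dim\operatorname{Sel}_\varphi(E)$ has an exponential tail. Since $\operatorname{rank}E(\mathbb Q)\le\dim J(t)+\dim\operatorname{Sel}_\varphi(E)$, Theorem 2 completes this case.

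### The remaining seven groups

Each of these families is, up to a $2$-isogeny, of the form $y^2=x(x+U)(x+V)$ with $U,V$ as in the table below. Its $2$-torsion is constant.

At a zero of $U$, $V$ or $U-V$, the node is split exactly when $V$, $U$ or $-U$ respectively is a square. Each of the three $2$-isogenies changes $I_\nu$ to $I_{2\nu}$ at the zeros of one of these polynomials, and to $I_{\nu/2}$ at the zeros of the other two.

The first change doubles the Tamagawa number at split primes. The second halves it at split primes, and at all primes if $\nu/2$ is odd. Otherwise the Tamagawa number is unchanged. The table lists the resulting weights (doubling, halving).

| $G$ | $U$ | $V$ | at $U$ | at $V$ | at $U-V$ |
|---|---|---|---|---|---|
| $2\times2$ | $a$ | $b$ | $(\frac12,1)$ | $(\frac12,1)$ | $(\frac12,1)$ |
| $4$ | $-a^2$ | $4b-a^2$ | $(\frac12,\frac12)$ | $(\frac12,1)$ | $(1,1)$ |
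| $2\times4$ | $a^2$ | $b^2$ | $(1,1)$ | $(1,1)$ | $(1,2)$ |
| $8$ | $-a^4$ | $b^2(b^2-2a^2)$ | $(1,1)$ | $(1,\frac32)$ | $(2,2)$ |
| $2\times6$ | $a^3(a+2b)$ | $b^3(b+2a)$ | $(\frac32,2)$ | $(\frac32,2)$ | $(\frac32,2)$ |
| $12$ | $-16a^2b^6$ | $(a^2+b^2)^3(a^2-3b^2)$ | $(\frac32,\frac32)$ | $(\frac32,2)$ | $(3,3)$ |
| $2\times8$ | $16a^4b^4$ | $(a^2-b^2)^4$ | $(2,2)$ | $(2,2)$ | $(2,3)$ |

In the last four rows, $U-V$ equals, up to sign,
$$(a^2-b^2)^2,\qquad(a-b)(a+b)^3,\qquad(a^2-b^2)^3(a^2+3b^2),$$
$$(a^2+b^2)^2(a^2+2ab-b^2)(a^2-2ab-b^2).$$

In every row, each doubling weight is strictly smaller than the sum of the other two halving weights. All three Tamagawa ratios therefore have negative drift. By the theorem of Koymans and Smith, the $2$-Selmer rank has an exponential tail, and hence so does the Mordell–Weil rank. ∎
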